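\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=29mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\FV}{\operatorname{FV}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bdry}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\rstr}{\mathbin{\llcorner}}

\begin{document}

\title[The isoperimetric gap theorem]{The sharp isoperimetric gap theorem\\ for Hadamard spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
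By a theorem of Wenger, the filling functions of a complete CAT(0) space grow more slowly than the Euclidean ones from the asymptotic rank on. We show that in these dimensions every integral cycle of large mass $v$ has a filling of mass $O(v\log v)$. No further assumption on the space is needed, and the bound is optimal for every rank at least two. The proof rests on an approximation theorem for Lipschitz maps on finite sets, which also shows that every finite-dimensional Hadamard space, in particular every Hadamard manifold, is an absolute Lipschitz retract.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{W05}, Wenger established isoperimetric inequalities of Euclidean type for all Hadamard spaces, that is, complete CAT(0) spaces, and in~\cite{W11} he determined the dimensions in which they can be improved. Let $X$ be such a space and let $\I_k(X)$ be its group of integral $k$-currents in the sense of Ambrosio--Kirchheim~\cite{AK}. The filling volume $\Fill(T)$ of a cycle $T\in\I_k(X)$ is the infimum of the masses $\mass(S)$ of all $S\in\I_{k+1}(X)$ with $\bdry S=T$, and
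\[
\FV_{k+1}(v):=\sup\{\Fill(T): T\in\I_k(X),\ \bdry T=0,\ \mass(T)\le v\}.
\]
The asymptotic rank $\nu$ of $X$ is the supremum of the dimensions of Euclidean balls that embed isometrically into some asymptotic cone of $X$, the basepoints being allowed to vary. For $1\le k<\nu$, the function $\FV_{k+1}$ grows like $v^{(k+1)/k}$. For $k\ge\max\{\nu,1\}$, on the other hand, \cite[Theorem~1.2]{W11} says that
\begin{equation}\label{eq:subeucl}
\lim_{v\to\infty}\frac{\FV_{k+1}(v)}{v^{(k+1)/k}}=0.
\end{equation}
The proof is a limiting argument, related to the compactness theorems for integral currents in varying spaces of Wenger~\cite{Wcpt} and Lang--Wenger~\cite{LW}, and it yields no rate. Gromov~\cite[6.B$_2$]{Gro} conjectured that the growth is linear if $X$ is proper and cocompact. For general Hadamard spaces, the question is whether there is a gap below the Euclidean exponent, and how wide it is.

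Rates have so far been obtained under additional hypotheses. For $\nu=1$ the exponent is arbitrarily close to one~\cite{W11}. Goldhirsch--Lang~\cite{GL} proved a linear inequality for cycles with controlled density. For $\nu=2$, exponents arbitrarily close to one were obtained by Dru\c{t}u--Lang--Papasoglu--Stadler~\cite{DLPS} for surfaces of bounded genus, and by Lang--Stadler--Urech~\cite{LSU} for general cycles in spaces of finite asymptotic Nagata dimension. Under the latter assumption, Peteranderl~\cite{Pet} proved the linear inequality for every $\nu$. Stadler~\cite{Sta} then showed that some assumption is needed for linearity: for every $\nu\ge2$ there is a Hadamard space of asymptotic rank $\nu$ in which $\FV_{\nu+1}(v)$ grows at least like $v\log v$. To our knowledge, \eqref{eq:subeucl} has remained the best general upper bound for every $\nu\ge2$.

Our main result closes the interval between these two bounds. It is proved in Section~\ref{sec:isop}.

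\begin{thm}\label{thm:main}
Let $X$ be a Hadamard space of asymptotic rank $\nu<\infty$, and let $k\ge\max\{\nu,1\}$. Then there is a constant $c=c(X,k)$ such that every cycle $T\in\I_k(X)$ satisfies
\[
\Fill(T)\le c\,\mass(T)\log(2+\mass(T)).
\]
\end{thm}

The space need not be proper or finite-dimensional, and $\spt T$ need not be bounded. Thus, for every Hadamard space and every $k\ge1$, either $\FV_{k+1}(v)$ grows like $v^{(k+1)/k}$, or it is $O(v\log v)$. We do not address the removal of the logarithm for cocompact spaces or for $\nu\le 1$. For $\nu\ge2$ the theorem is optimal in every dimension:

\begin{prop}\label{prop:optimal}
For all $k\ge\nu\ge2$ there exist a proper Hadamard space of asymptotic rank $\nu$ and a constant $c>0$ such that $\FV_{k+1}(v)\ge c\,v\log v$ for all large $v$.
\end{prop}

For $k=\nu$ this is Stadler's theorem. The other cases need only a small change in his construction, see Section~\ref{sec:optimal}.

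The spaces in question can have infinite asymptotic Nagata dimension, so the coverings used in~\cite{LSU,Pet} are not available. The next result, proved in Section~\ref{sec:approx}, provides a substitute. It says that any $N$ points of $X$ can be moved by a distance of order $R\log N$, with a Lipschitz constant independent of $N$, into a position in which there is a controlled partition of unity at scale $R$. We write $B(x,r)$ for closed balls.

\begin{thm}\label{thm:approx}
Let $X$ be a Hadamard space of finite asymptotic rank. There are constants $\Lambda\ge1$ and $R_0\ge0$ with the following property. Let $R>R_0$, let $Z$ be a metric space, and let $f\colon A\to X$ be a $1$-Lipschitz map on a set $A\subset Z$ with $N$ points, $1\le N<\infty$. Then there exist a $\Lambda$-Lipschitz map $F\colon Z\to X$, finitely many Lipschitz functions $g_\beta\colon Z\to[0,1]$, and points $z_\beta\in X$ such that
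\begin{enumerate}
\item[(i)] $d(F(a),f(a))\le\Lambda R(1+\log N)$ for all $a\in A$;
\item[(ii)] $\sum_\beta g_\beta(x)\ge\frac12$ and $\sum_\beta\Lip(g_\beta|_{B(x,R)})\le\Lambda/R$ for all $x\in Z$;
\item[(iii)] $F(\{g_\beta>0\})\subset B(z_\beta,\Lambda R)$ for all $\beta$.
\end{enumerate}
If $X$ has geometric dimension at most $n$, one can take $R_0=0$ and $\Lambda=\Lambda(n)$.
\end{thm}

Here the geometric dimension is the supremum of the topological dimensions of compact subsets, see Kleiner~\cite{Kle}. Letting $R$ tend to zero, we obtain in Section~\ref{sec:extension} a second application.

\begin{thm}\label{thm:extension}
For every $n$ there is a constant $c_n$ such that the following holds. If $X$ is a Hadamard space of geometric dimension at most $n$ and $A$ is a non-empty subset of a metric space $Z$, then every $\lambda$-Lipschitz map $A\to X$ has a $c_n\lambda$-Lipschitz extension $Z\to X$. In particular, every Hadamard manifold is an absolute Lipschitz retract, with a constant depending only on its dimension.
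\end{thm}

Lang--Pavlovi\'c--Schroeder~\cite{LPS} proved the extension property for Hadamard manifolds that are two-dimensional, homogeneous, or negatively pinched. By Lang--Schlichenmaier~\cite{LS} it holds for all Hadamard spaces of finite Nagata dimension, a class that includes the three-dimensional manifolds~\cite{JL,PS}. As far as we know, it was open for general Hadamard manifolds of dimension at least four. It fails for infinite-dimensional Hilbert space.

We outline the proof of Theorem~\ref{thm:approx} for $R=1$. With $x\in Z$ we associate the convex function
\[
z\mapsto\log\sum_{a\in A}\exp\bigl(d(z,f(a))-d(x,a)\bigr)
\]
on $X$. It depends on $x$ in a Lipschitz way, and for $x\in A$ it is within $\log N$ of $d(\cdot,f(x))$. This is the source of the logarithm. Its minimum points may be unstable, because the function can be nearly constant along long valleys. We therefore add a term that measures the distance to the far ends of these valleys, and iterate. A step that fails to produce a sharp minimum produces a new direction, almost orthogonal to the earlier ones, so the rank bounds the number of steps. To keep the constants independent of $N$, we have to choose random almost minimum points whose laws vary in a controlled way with $x$. This is done by means of a Helly-type lemma.

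Several ideas come from elsewhere. The last step in the proof of Theorem~\ref{thm:main}, in which a minimal filling is deformed at one large scale and a term is absorbed by means of~\eqref{eq:subeucl}, is due to Peteranderl~\cite{Pet}. Proposition~\ref{prop:compress} is a stable compression scheme in the sense of learning theory~\cite{BHMZ}, and its use in Proposition~\ref{prop:random} is modelled on the random sampling of Clarkson--Shor~\cite{CS}. Exponential weights with Lipschitz logarithms are a basic device of differential privacy~\cite{MT}. The random partition in Lemma~\ref{lem:partition} is that of Kleinberg--Tardos~\cite{KT}. No results from these four sources are needed.

\section{Convex sets and functions in spaces of finite rank}\label{sec:convex}

Throughout, $X$ is a Hadamard space, and convex sets are understood to be closed. We write $N_t(C)$ for the closed $t$-neighborhood of a set $C$. If $C$ is convex and non-empty, then the nearest point projection onto $C$ is $1$-Lipschitz, the function $d(\cdot,C)$ is convex, and $d(\cdot,N_t(C))=\max\{d(\cdot,C)-t,0\}$. We refer to~\cite{BH} for these facts and for ultralimits.

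The barycenter of a random point $\xi\in X$ with finitely many values is the minimum point $b$ of $\E\,d(\cdot,\xi)^2$. It satisfies Jensen's inequality $u(b)\le\E\,u(\xi)$ for continuous convex functions $u$, and it is a $1$-Lipschitz function of the law of $\xi$ with respect to the $L^1$ Wasserstein distance~\cite[Theorems~6.2 and~6.3]{Stu}.

\subsection{Frames and thin sets}

We first put the bound on the rank into a finite form. Fix an integer $\nu\ge0$.

\begin{defn}\label{def:frame}
Let $0<\eta<1$ and $r>0$. Given points $z,y_0,\dots,y_\nu\in X$, put $b_\nu:=z$ and let $b_{j-1}$ be the midpoint of $b_j$ and $y_j$. These points and convex sets $C_j\ni y_j$ form an $(\eta,r)$-frame if, for $j=0,\dots,\nu$,
\[
d(z,y_j)\le r,\qquad d(b_j,C_j)\ge(1-\eta)r,\qquad d(y_i,C_j)\le(1+\eta)r\quad\text{for all } i>j.
\]
\end{defn}

\begin{lem}\label{lem:frame}
If $X$ has asymptotic rank at most $\nu$, then there are $\eta\in(0,1)$ and $R_0\ge0$ such that $X$ contains no $(\eta,r)$-frame with $r>R_0$. If $X$ has geometric dimension at most $\nu$, this holds with $R_0=0$ and $\eta=\eta(\nu)$.
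\end{lem}

\begin{proof}
Suppose that one of the assertions fails. Then there is a sequence of $(\eta_l,r_l)$-frames with $\eta_l\to0$. In the first case they lie in $X$ and $r_l\to\infty$, and in the second case they lie in spaces of geometric dimension at most $\nu$. Rescale by $1/r_l$ and pass to an ultralimit based at the points $z$. We obtain a Hadamard space $X_\omega$ with a configuration as in Definition~\ref{def:frame} for $\eta=0$ and $r=1$. The space $X_\omega$ contains no Euclidean $(\nu+1)$-simplex. In the second case this is because the bound on the dimension passes to ultralimits, see~\cite[Lemma~11.1]{Lyt} or~\cite[Section~2]{CL}.

We show by downward induction that $z,y_{j+1},\dots,y_\nu$ are the vertices of an isometrically embedded Euclidean simplex $\Delta_j$ of dimension $\nu-j$ with $b_j$ in its relative interior. For $j=-1$ this is a contradiction. Start with $\Delta_\nu=\{z\}$. Given $\Delta_j$, the convex function $d(\cdot,C_j)$ is at most $1$ at its vertices and at least $1$ at $b_j$, so it equals $1$ on $\Delta_j$. Let $p$ be the projection onto $C_j$; then $p(z)=y_j$. For distinct $w,w'\in\Delta_j$, the segments $[w,p(w)]$ and $[w',p(w')]$ both realize the distance between the convex sets $\Delta_j$ and $C_j$. Hence $p(w)\ne p(w')$, the quadrilateral $w,w',p(w'),p(w)$ has four angles of at least $\pi/2$, and it spans a flat rectangle~\cite[II.2.4, II.2.11]{BH}. So these segments form an isometric copy of $\Delta_j\times[0,1]$. Let $\Delta_{j-1}$ be the cone over $\Delta_j\times\{0\}$ with apex $(z,1)=y_j$.
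\end{proof}

\emph{For the rest of Section~\ref{sec:convex} we fix $\eta\in(0,1)$ and assume that $X$ is bounded and contains no $(\eta,r)$-frame with $r\ge1$.} Unless stated otherwise, constants depend only on $\nu$ and $\eta$, and in particular not on the diameter of $X$. Since $X$ is bounded, convex Lipschitz functions on $X$ attain their minimum.

Let $Y'\subset Y$ be convex sets. We say that $Y'$ is \emph{$r$-thin in $Y$ at $b\in Y'$} if there exist a convex set $C\subset Y$ and a number $t\ge r$ such that
\[
Y'\subset N_t(C)\quad\text{and}\quad d(b,C)\ge t-\eta r.
\]

\begin{lem}\label{lem:thin}
Let $r\ge1$ and $z\in X$. There are no convex sets $Y_0\supset\dots\supset Y_{\nu+1}\ni z$ such that each $Y_{j+1}$ is $r$-thin in $Y_j$ at all points of $Y_{j+1}\cap B(z,r)$.
\end{lem}

\begin{proof}
Given such sets, we construct an $(\eta,r)$-frame, starting with $j=\nu$. Suppose that $y_i\in Y_i\cap B(z,r)$ has been chosen for all $i>j$. Then $b_j\in Y_{j+1}\cap B(z,r)$. Take $C\subset Y_j$ and $t$ as in the definition of thinness at $b_j$, and put $C_j:=N_{t-r}(C)$. Let $y_j$ be the point at distance $\min\{r,d(z,C)\}$ from $z$ on the shortest segment from $z$ to $C$. Then $y_j\in C_j\cap Y_j\cap B(z,r)$, $d(b_j,C_j)\ge(1-\eta)r$, and $d(y_i,C_j)\le r$ for $i>j$.
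\end{proof}

\subsection{Intersections of convex sets}

We need a weak form of Helly's theorem with an additive error. Compare~\cite{Kle} for finite-dimensional spaces and~\cite[Theorem~6.1]{BF} for hyperbolic spaces. A family of sets is called $m$-intersecting if any $m$ or fewer of its members have a common point.

\begin{lem}\label{lem:helly}
There are constants $m\ge1$ and $\delta\ge1$ such that for every $m$-intersecting family of at most $2m+1$ convex sets, some point of $X$ is within distance $\delta$ of all members.
\end{lem}

\begin{proof}
By a \emph{system} we mean a convex set $Y$ together with a finite family $(C_i)_{i\in I}$ of at least two convex subsets of $Y$ that is $(|I|-1)$-intersecting. Write $u_i:=d(\cdot,C_i)$. The \emph{defect} of the system is $\rho:=\inf_Y\max_iu_i$; by projection to $Y$, this is also the infimum over $X$. Its \emph{core} is $K:=\{z\in Y:\max_iu_i(z)\le3\rho\}$. Put $\rho_0:=10^{\nu+1}$ and fix an integer $M\ge\rho_0/\eta$.

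We claim that if $10\le\rho\le\rho_0$ and $|I|=Ml$ with $l\ge2$, then there is a system in a set $Y'\subset Y$ with $l$ members, defect $\rho/10$ and core $K'\subset K$, such that $Y'$ is $1$-thin in $Y$ at all points of $Y'\cap N_1(K')$.

Put $s:=\rho/2$ and $\gamma:=s/M\le\eta/2$. Divide $I$ into blocks $J_1,\dots,J_M$ of size $l$. The numbers
\[
V_h:=\inf_Y\max_{i\in I}\bigl(u_i-s\,1_{J_1\cup\dots\cup J_h}(i)\bigr)
\]
decrease from $V_0=\rho$ to $V_M=s$, so $V_{h-1}\le V_h+\gamma$ for some $h$. Put $V:=V_h$, $J:=J_h$ and $s_i:=s\,1_{J_1\cup\dots\cup J_{h-1}}(i)$. For $\tau\ge0$ and $i\in J$ define
\[
u:=\max_{i'\in I\setminus J}(u_{i'}-s_{i'}),\qquad Y(\tau):=Y\cap\{u\le\tau\},\qquad D_i:=\{u_i\le V+2\gamma\}.
\]
A point lying in all $C_{i'}$ with $i'\ne i$ lies in $Y(\tau)$ and in all $D_{i'}$ with $i'\in J\setminus\{i\}$. Hence the sets $Y(\tau)\cap D_i$, $i\in J$, form a system in $Y(\tau)$. Let $\sigma(\tau)$ be its defect. This is the infimum of $\max_id(z,w_i)$ over all $z\in X$ and $w_i\in Y(\tau)\cap D_i$. Joining two such configurations by geodesics, we see that $\sigma$ is convex, and so it is continuous on $(0,\infty)$. Since $V_{h-1}<V+2\gamma$, we have $\sigma(V+2\gamma)=0$. Furthermore, for $z\in Y$,
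\begin{equation}\label{eq:forced}
\max_{i\in J}d(z,D_i)<s-2\gamma\quad\text{implies}\quad u(z)\ge V,
\end{equation}
because the first condition gives $u_i(z)-s<V$ for all $i\in J$. In particular, for $\tau<V$,
\[
\sigma(\tau)\ge s-2\gamma>\tfrac{3}{10}\rho+1.
\]
Therefore $\sigma(\tau)=\rho/10$ for some $\tau\in[V,V+2\gamma]$. We take the corresponding system in $Y':=Y(\tau)$. On its core $K'$ we have $u_i\le\tau+s\le3\rho$ for $i\notin J$ and $u_i\le V+2\gamma+\frac3{10}\rho\le3\rho$ for $i\in J$, so $K'\subset K$. If $b\in Y'\cap N_1(K')$, then $u(b)\ge V\ge\tau-\eta$ by~\eqref{eq:forced}. Choose $i\notin J$ with $u(b)=u_i(b)-s_i$. Then $C:=C_i$ and $t:=\tau+s_i$ show that $Y'$ is $1$-thin in $Y$ at $b$. This proves the claim.

Now put $m:=2M^{\nu+1}-1$. If a system in $X$ with $m+1$ members had defect $\rho_0$, we could apply the claim $\nu+1$ times and choose $z$ in the last core, in contradiction to Lemma~\ref{lem:thin}. A larger defect is reduced to $\rho_0$ by passing to neighborhoods of the sets. So every system with $m+1$ members has defect less than $\rho_0$. The same holds for systems with more members, as one sees by replacing some of the sets by their intersection. By induction on $h$, the $h\rho_0$-neighborhoods of the members of an $m$-intersecting family of convex sets are $(m+h)$-intersecting. Take $\delta:=(m+1)\rho_0$.
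\end{proof}

The next result locates an approximate common point of arbitrarily many convex sets in terms of boundedly many of them, in a way that is not affected by discarding others.

\begin{prop}\label{prop:compress}
There are constants $m_1,\delta_1$ with the following property. Let $(C_i)_{i\in I}$ be a finite family of convex sets, and call $\Pi\subset I$ feasible if $\bigcap_{i\in\Pi}C_i\ne\emptyset$, the empty set being feasible. Then one can assign to every feasible $\Pi$ a subset $\kappa(\Pi)\subset\Pi$, and to every value $\beta$ of $\kappa$ a point $z_\beta\in X$, such that
\begin{enumerate}
\item[(i)] $|\kappa(\Pi)|\le m_1$;
\item[(ii)] $\kappa(\Pi')=\kappa(\Pi)$ whenever $\kappa(\Pi)\subset\Pi'\subset\Pi$;
\item[(iii)] $d(z_{\kappa(\Pi)},C_i)\le\delta_1$ for all $i\in\Pi$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $m,\delta$ be as in Lemma~\ref{lem:helly}, and put $r:=\delta/\eta$. Fix a linear order on the subsets of $I$ and a basepoint in every non-empty convex subset of $X$. For a feasible $\Pi$ we run the following procedure. At stage $j$ we have a non-empty convex set $Y_j$ and an $m$-intersecting family of convex sets
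\[
C_i^j\subset Y_j\cap N_{j(r+\delta)}(C_i),\qquad i\in\Pi,
\]
beginning with $Y_0:=X$ and $C_i^0:=C_i$. Let $o$ be the basepoint of $Y_j$. Among the sets $J\subset\Pi$ with $|J|\le m$, let $J_j$ be the first one that maximizes the distance from $o$ to $\bigcap_{i\in J}N_r(C_i^j)$, and let $V$ be this distance. If $V<r$, we stop with output $o$. Then $d(o,C_i)\le2r+j(r+\delta)$ for all $i\in\Pi$. If $V\ge r$, we put
\[
Y_{j+1}:=Y_j\cap B(o,V+\delta)\cap\bigcap_{i\in J_j}N_{r+\delta}(C_i^j),\qquad C_i^{j+1}:=Y_{j+1}\cap N_{r+\delta}(C_i^j).
\]
Let $J\subset\Pi$ with $|J|\le m$. By the choice of $V$, the ball $B(o,V)$ and the sets $N_r(C_i^j)$ with $i\in J\cup J_j$ form an $m$-intersecting family. By Lemma~\ref{lem:helly} some point is within distance $\delta$ of all of them. Its projection to $Y_j$ lies in $Y_{j+1}$ and in $C_i^{j+1}$ for all $i\in J$. So the procedure can be continued.

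Every $b\in Y_{j+1}$ satisfies either $d(b,o)\ge V$ or $d(b,C_i^j)>r$ for some $i\in J_j$. Since $\delta=\eta r$ and $V\ge r$, it follows that $Y_{j+1}$ is $r$-thin in $Y_j$ at all of its points. By Lemma~\ref{lem:thin}, the procedure stops at some stage $j\le\nu$. Put $\kappa(\Pi):=J_0\cup\dots\cup J_j$. If $\kappa(\Pi)\subset\Pi'\subset\Pi$, then the procedure for $\Pi'$ selects the same sets $J_0,\dots,J_j$ and has the same output. This proves~(ii) and shows that the output depends only on $\beta=\kappa(\Pi)$. We call it $z_\beta$. Then (i) and~(iii) hold with $m_1:=(\nu+1)m$ and $\delta_1:=2r+\nu(r+\delta)$.
\end{proof}

\subsection{Random minimum points}

Let $Z$ be any metric space.

\begin{defn}
An $L$-family is a family $\Phi=(\Phi_x)_{x\in Z}$ of functions on $X$ of the form
\[
\Phi_x(z)=\log\sum_{\omega\in\Omega}\exp\bigl(u_\omega(z)+a_\omega(x)\bigr),
\]
where $\Omega$ is finite and non-empty, each $u_\omega\colon X\to\R$ is convex and $L$-Lipschitz, and each $a_\omega\colon Z\to\R$ is $L$-Lipschitz. It is normalized if $\min_X\Phi_x=0$ for all $x$.
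\end{defn}

Note that $\Phi_x(z)$ is convex in $z$ and $L$-Lipschitz in each variable. The sum of an $L$-family and an $L'$-family is an $(L+L')$-family, and the normalization $\Phi_x-\min_X\Phi_x$ of an $L$-family is a $2L$-family.

\begin{prop}\label{prop:random}
For every $L$ there is a constant $c=c(\nu,\eta,L)$ such that the following holds. For every normalized $L$-family $\Phi$ there exist finitely many points $z_\beta\in X$ and numbers $q_x(\beta)>0$ with $\sum_\beta q_x(\beta)=1$, for $x\in Z$, such that each function $x\mapsto\log q_x(\beta)$ is $c$-Lipschitz and
\[
\sum_{\beta:\ \Phi_x(z_\beta)\le c}q_x(\beta)\ge\frac1c\qquad\text{for all }x\in Z.
\]
\end{prop}

\begin{proof}
Let $I$ be the finite set of pairs $i=(\omega,t)\in\Omega\times\Z$ with $\min u_\omega\le t\le\sup u_\omega$, and put
\[
C_i:=\{u_\omega\le t\},\qquad\varrho_x(i):=\exp(t+a_\omega(x)).
\]
Let $\kappa$ and $z_\beta$ be given by Proposition~\ref{prop:compress}. They do not depend on $x$. Write $I_\beta:=\{i\in I:d(z_\beta,C_i)>\delta_1\}$. We view $\varrho_x$ as a measure on $I$ and record two estimates. If $z^*$ is a minimum point of $\Phi_x$, then summation of a geometric series gives
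\begin{equation}\label{eq:violated}
\varrho_x(\{i:z^*\notin C_i\})\le2e^{\Phi_x(z^*)}=2.
\end{equation}
Next, given $\beta$ and $\omega$, let $t$ be the largest integer less than $u_\omega(z_\beta)-L\delta_1$. Either $(\omega,t)\in I_\beta$, or $t<\min u_\omega\le u_\omega(z^*)$. Since $u_\omega(z_\beta)\le t+L\delta_1+1$, summation over $\omega$ gives
\begin{equation}\label{eq:value}
e^{\Phi_x(z_\beta)}\le e^{L\delta_1+1}\bigl(\varrho_x(I_\beta)+1\bigr).
\end{equation}

For a positive function $\varrho$ on $I$, let $\Pi$ be a random subset of $I$ containing each $i$ independently with probability $1-e^{-\varrho(i)}$. For a value $\beta$ of $\kappa$, let $P_\varrho(\beta)$ be the probability that $\Pi$ is feasible and $\kappa(\Pi)=\beta$. It is positive, because $\kappa(\beta)=\beta$. We have
\[
P_\varrho(\beta)=Q_\varrho(\beta)\prod_{i\in\beta}\bigl(1-e^{-\varrho(i)}\bigr),
\]
where $Q_\varrho(\beta)$ is the probability that $\Pi\cup\beta$ is feasible and $\kappa(\Pi\cup\beta)=\beta$. By Proposition~\ref{prop:compress}(ii), this property of $\Pi$ is inherited by subsets. So $Q_\varrho(\beta)$ is non-increasing in $\varrho$. As $1-e^{-\lambda a}\le\lambda(1-e^{-a})$ for $\lambda\ge1$ and $a\ge0$, it follows that
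\begin{equation}\label{eq:thinning}
P_\varrho(\beta)\le e^{m_1s}P_{\varrho'}(\beta)\qquad\text{whenever }\varrho'\le\varrho\le e^s\varrho'.
\end{equation}
Moreover, $\Pi$ is distributed like the union of two independent random sets associated with $\varrho/2$. If $\Pi$ has the property defining $Q_\varrho(\beta)$, then so does the first of these sets, and the second is disjoint from $I_\beta$ by Proposition~\ref{prop:compress}(iii). Hence
\begin{equation}\label{eq:tail}
P_\varrho(\beta)\le2^{m_1}e^{-\varrho(I_\beta)/2}P_{\varrho/2}(\beta).
\end{equation}

Now define
\[
\tilde q_x(\beta):=\int_0^1P_{\lambda\varrho_x}(\beta)\,d\lambda.
\]
For $x,x'\in Z$ and $s:=L\,d(x,x')$ we have $e^{-s}\varrho_{x'}\le\varrho_x\le e^s\varrho_{x'}$, so by~\eqref{eq:thinning}
\[
\tilde q_x(\beta)\le e^{2m_1s}\int_0^1P_{\lambda e^{-s}\varrho_{x'}}(\beta)\,d\lambda\le e^{(2m_1+1)s}\,\tilde q_{x'}(\beta).
\]
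Let $\frac12\le\lambda\le1$. By~\eqref{eq:violated}, $\sum_\beta P_{\lambda\varrho_x}(\beta)\ge e^{-2}$. By~\eqref{eq:tail}, the terms with $\varrho_x(I_\beta)>w$ contribute at most $2^{m_1}e^{-w/4}$ to this sum. Choose the constant $w$ so that this equals $e^{-2}/2$. Then the set of all $\beta$ with $\varrho_x(I_\beta)\le w$ has $\tilde q_x$-measure at least $e^{-2}/4$, and on this set $\Phi_x(z_\beta)$ is bounded by~\eqref{eq:value}. The total mass of $\tilde q_x$ is at most $1$. Dividing by it, we obtain $q_x$.
\end{proof}

\subsection{Sharp minima}\label{sec:sharp}

Let $f\colon A\to X$ be a map on a non-empty finite set $A\subset Z$. Let $\eps=\eps(\nu,\eta)\in(0,1)$ be a small constant, to be fixed in~\eqref{eq:eps} below. Put
\[
\Psi^0_x(z):=\log\sum_{a\in A}\exp\bigl(d(z,f(a))-d(x,a)\bigr),
\]
and let $\Phi^0$ be the normalization of $\Psi^0$. For $j=1,\dots,\nu+1$, apply Proposition~\ref{prop:random} to $\Phi^{j-1}$ to get points $z^j_\beta$ and weights $q^j_x(\beta)$, put
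\begin{equation}\label{eq:psi}
\Psi^j_x(z):=\log\sum_\beta q^j_x(\beta)\exp\bigl(d(z,z^j_\beta)-\eps^{-1}\Phi^{j-1}_x(z^j_\beta)\bigr),
\end{equation}
and let $\Phi^j$ be the normalization of $\Phi^{j-1}+\Psi^j$. Thus $\Phi_x^j$ and $\Psi_x^0+\dots+\Psi_x^j$ differ by a constant. Below, $c\ge1$ denotes varying constants that depend only on $\nu$, $\eta$ and $\eps$. By induction, all $\Phi^j$ and $\Psi^j$ are $c$-families, and $\Psi^j_x\ge-c$ for $j\ge1$.

We call $\Phi^j_x$ \emph{$D$-sharp at $w\in X$} if $\Phi^j_x\ge d(\cdot,w)-D$. This property persists under the iteration.

\begin{lem}\label{lem:persist}
If $\Phi^{j-1}_x$ is $D$-sharp at $w$, where $D\ge1$, then $|\Psi^j_x-d(\cdot,w)|\le cD$, and $\Phi^j_x$ is $cD$-sharp at $w$.
\end{lem}

\begin{proof}
As $\eps^{-1}\Phi^{j-1}_x\ge d(\cdot,w)-D$, each exponent in~\eqref{eq:psi} is at most $d(z,w)+D$. So $\Psi^j_x\le d(\cdot,w)+D$. The points $z^j_\beta$ at which $\Phi^{j-1}_x\le c$ lie in $B(w,D+c)$ and have total weight at least $1/c$, whence $\Psi^j_x\ge d(\cdot,w)-cD$. Finally, a minimum point of $\Phi^{j-1}_x$ lies in $B(w,D)$. Therefore $\min(\Phi^{j-1}_x+\Psi^j_x)\le2D$, and $\Phi^j_x\ge\Psi^j_x-2D$.
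\end{proof}

\begin{prop}\label{prop:sharp}
For every $x\in Z$, the function $\Phi^\nu_x$ is $c$-sharp at some point.
\end{prop}

\begin{proof}
We fix $x$ and drop it from the notation. Let $z$ be a minimum point of $\Phi^\nu$. For $0\le j\le\nu$, the function $e^{\Psi^j}$ is a finite sum $\sum_pa_pe^{d(\cdot,p)}$ over points $p\in X$, with $a_p>0$. Let $\xi_0,\dots,\xi_\nu$ be independent random points, where $\xi_j$ equals $p$ with probability $a_pe^{d(z,p)-\Psi^j(z)}$. Then
\begin{equation}\label{eq:moment}
\E\exp\bigl(d(w,\xi_j)-d(z,\xi_j)\bigr)=\exp\bigl(\Psi^j(w)-\Psi^j(z)\bigr)
\end{equation}
for all $w\in X$, and for $j\ge1$ it follows from~\eqref{eq:psi} that
\begin{equation}\label{eq:penalty}
\E\exp\bigl(\eps^{-1}\Phi^{j-1}(\xi_j)-d(z,\xi_j)\bigr)=e^{-\Psi^j(z)}\le c_0,
\end{equation}
with $c_0=c_0(\nu,\eta,\eps)$. Fix a constant $r\ge1$ such that $c_0e^{-r}\le\eps$ and $e^{-\eps r}\le\eps$.

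Suppose first that $\Prob(d(z,\xi_j)\le r)\ge\eps$ for some $j$. By~\eqref{eq:moment},
\[
\Psi^j(w)-\Psi^j(z)\ge d(w,z)-2r+\log\eps\qquad\text{for all }w\in X.
\]
If $j=0$, this shows that $\Phi^0$ is $c$-sharp at $z$. If $j\ge1$, then by~\eqref{eq:penalty} there is a point of $B(z,r)$ at which $\Phi^{j-1}\le c$. Hence $\Phi^{j-1}(z)\le c$, and
\[
\Phi^j(w)\ge\Phi^j(w)-\Phi^j(z)\ge\Psi^j(w)-\Psi^j(z)-\Phi^{j-1}(z)\ge d(w,z)-c.
\]
In both cases the assertion follows from Lemma~\ref{lem:persist}.

It remains to exclude that $\Prob(d(z,\xi_j)\le r)<\eps$ for all $j$. Assuming this, we shall construct an $(\eta,r)$-frame. Call a value $p$ of $\xi_j$ \emph{good} if $d(z,p)>r$ and, in case $j\ge1$, $\Phi^{j-1}(p)\le2\eps\,d(z,p)$. By~\eqref{eq:penalty} and Markov's inequality, $\xi_j$ is good with probability at least $1-2\eps$. If $j\ge1$ and $p$ is good, then, since $\Phi^{j-1}$ is convex and non-negative,
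\begin{equation}\label{eq:valley}
\sum_{i<j}\bigl(\Psi^i(y)-\Psi^i(z)\bigr)\le2\eps\,d(z,y)\qquad\text{for all }y\in[z,p].
\end{equation}

\emph{Step 1: no $\Psi^j$ has a direction of steep descent at $z$.} Let $T_z$ be the completed tangent cone at $z$, which is a Hadamard space~\cite[II.3.19]{BH}, and write $\langle u,v\rangle:=|u||v|\cos\angle(u,v)$. For a unit vector $u$, the function $\langle u,\cdot\rangle$ is the negative of a Busemann function, so it is concave and $1$-Lipschitz. Let $e_j\in T_z$ be the unit direction of $[z,\xi_j]$, with $e_j:=0$ if $\xi_j=z$. Put
\[
h_j:=\E\langle e_j,\cdot\rangle,\qquad H_j:=h_0+\dots+h_j,
\]
and for any function $h$ of this kind let $\|h\|:=\sup_{|v|\le1}h(v)\ge0$. By the first variation formula~\cite[II.3.6]{BH}, the derivative of $\Psi^j$ at $z$ along a geodesic with unit direction $v$ is $-h_j(v)+\Prob(\xi_j=z)$. As $z$ is a minimum point of $\Psi^0+\dots+\Psi^\nu$,
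\begin{equation}\label{eq:top}
\|H_\nu\|\le(\nu+1)\eps.
\end{equation}
Let $1\le j\le\nu$. By~\eqref{eq:valley}, $H_{j-1}(e_j)\ge-2\eps$ if $\xi_j$ is good, and in any case $H_{j-1}(e_j)\ge-\nu$. Thus
\begin{equation}\label{eq:gram}
G_j:=\sum_{i<j}\E\langle e_i,e_j\rangle\ge-2(\nu+1)\eps.
\end{equation}
If $e$ is a random vector in the unit ball of $T_z$ and $h=\E\langle e,\cdot\rangle$, then the barycenter $b$ of $e$ minimizes $|v|^2-2h(v)$. By homogeneity, $|b|=\|h\|\le1$ and $h(b)=\|h\|^2$. Let $b$ be the barycenter of $e_j$, and let $b'$ be the barycenter of the average of the laws of $e_0,\dots,e_{j-1}$. Jensen's inequality gives $H_{j-1}(b)\ge G_j$ and $h_j(b')\ge G_j/j$. Hence
\[
\|H_j\|\ge H_j(b)\ge\|h_j\|^2+G_j,\qquad
\|H_j\|\ge H_j(b')\ge\frac{\|H_{j-1}\|^2+G_j}{j}.
\]
From these inequalities, \eqref{eq:top} and~\eqref{eq:gram}, we obtain by downward induction that $\|h_j\|\le\theta$ for $j=0,\dots,\nu$, where $\theta\ge\eps$ depends only on $\nu$ and $\eps$ and tends to $0$ with $\eps$. We fix $\eps=\eps(\nu,\eta)$ so that
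\begin{equation}\label{eq:eps}
\alpha:=(\nu+2)\theta\le\eta/4.
\end{equation}
If $v$ is the direction of $[z,w]$, then $d(w,\xi_j)-d(z,\xi_j)\ge-\langle e_j,v\rangle\,d(z,w)$ by convexity. Together with~\eqref{eq:moment} and the convexity of the exponential function, this yields
\begin{equation}\label{eq:balanced}
\Psi^j(w)-\Psi^j(z)\ge\E\bigl(d(w,\xi_j)-d(z,\xi_j)\bigr)\ge-\theta r\qquad\text{for }w\in B(z,r).
\end{equation}

\emph{Step 2: construction of the frame.} We proceed downward from $j=\nu$. Suppose that for each $i>j$ a point $y_i$ has been chosen at distance $r$ from $z$ on the segment from $z$ to a good value of $\xi_i$. This determines $b_j\in B(z,r)$. By~\eqref{eq:valley} for the index $i$ and by~\eqref{eq:balanced},
\[
\Psi^j(y_i)-\Psi^j(z)\le2\eps r+(i-1)\theta r\le(\nu+1)\theta r.
\]
Consider the random function $g:=d(\cdot,\xi_j)-d(z,\xi_j)$. By~\eqref{eq:moment} and Markov's inequality, $\Prob(g(y_i)>\alpha r)\le e^{-\theta r}\le\eps$. So the event $\mathcal E$ that $\xi_j$ is good and $g(y_i)\le\alpha r$ for all $i>j$ has probability at least $1-(\nu+2)\eps\ge1-\alpha\ge\frac12$. Since always $g(b_j)\le r$, it follows from~\eqref{eq:balanced} that
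\[
\E\bigl(g(b_j)1_{\mathcal E}\bigr)\ge-\theta r-\alpha r\ge-2\alpha r.
\]
Hence there is a value $p$ of $\xi_j$ for which $\mathcal E$ occurs and $g(b_j)\ge-4\alpha r$. Let $y_j\in[z,p]$ be at distance $r$ from $z$, and put $C_j:=B(p,d(z,p)-r)$. Then $y_j\in C_j$ and $d(\cdot,C_j)=\max\{r+g,0\}$. By~\eqref{eq:eps}, the conditions of Definition~\ref{def:frame} hold for the index $j$. We arrive at an $(\eta,r)$-frame with $r\ge1$, contrary to our standing assumption.
\end{proof}

\section{Proofs of the main results}

\subsection{The approximation theorem}\label{sec:approx}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $\nu$ be the asymptotic rank of $X$, or put $\nu:=n$ for the last assertion, and take $\eta$ and $R_0$ from Lemma~\ref{lem:frame}. Divide the metrics of $X$ and $Z$ by $R$, and replace $X$ by a closed ball containing $f(A)$. Then $R=1$, and the standing assumption of Section~\ref{sec:convex} is satisfied. It suffices to prove the theorem with $\Lambda$ depending only on $\nu$ and $\eta$.

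We use the families of Section~\ref{sec:sharp} and write $\Psi:=\Psi^{\nu+1}$ and $z_\beta:=z^{\nu+1}_\beta$. By Proposition~\ref{prop:sharp} and Lemma~\ref{lem:persist}, for every $x\in Z$ there is a point $w_x$ with $|\Psi_x-d(\cdot,w_x)|\le c$. The numbers $q^{\nu+1}_x(\beta)\exp(-\eps^{-1}\Phi^\nu_x(z_\beta))$ have a sum between $1/c$ and $1$. Dividing by it, we obtain probability weights $p_x(\beta)$ such that $\log p_x(\beta)$ is $c$-Lipschitz in $x$ and
\[
\sum_\beta p_x(\beta)e^{d(w_x,z_\beta)}\le c\,e^{\Psi_x(w_x)}\le c.
\]
Let $F(x)$ be the barycenter of the points $z_\beta$ with the weights $p_x(\beta)$. By Jensen's inequality $d(F(x),w_x)\le c$. Consequently
\begin{equation}\label{eq:final}
\sum_\beta p_x(\beta)e^{d(F(x),z_\beta)}\le c\qquad\text{and}\qquad|\Psi_x-d(\cdot,F(x))|\le c.
\end{equation}

If $d(x,x')\le2$, then
\begin{equation}\label{eq:weights}
|p_x(\beta)-p_{x'}(\beta)|\le c\,d(x,x')\,p_x(\beta),
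\end{equation}
and the Wasserstein estimate for barycenters gives
\[
d(F(x),F(x'))\le\sum_\beta|p_x(\beta)-p_{x'}(\beta)|\,d(F(x),z_\beta)\le c\,d(x,x').
\]
If $d(x,x')>2$, then $d(F(x),F(x'))\le\Psi_{x'}(F(x))+c\le c\,d(x,x')$ by~\eqref{eq:final}, because $\Psi$ is a $c$-family. Thus $F$ is $c$-Lipschitz.

Let $a\in A$. Since $f$ is $1$-Lipschitz,
\[
d(\cdot,f(a))\le\Psi^0_a\le d(\cdot,f(a))+\log N.
\]
So $\Phi^0_a$ is $(1+\log N)$-sharp at $f(a)$, and Lemma~\ref{lem:persist} shows that $|\Psi_a-d(\cdot,f(a))|\le c(1+\log N)$. Evaluating at $F(a)$ and using~\eqref{eq:final}, we get~(i).

By~\eqref{eq:final} there is a constant $t_0$ such that, for every $x$, the points $z_\beta$ in $B(F(x),t_0)$ have total $p_x$-weight at least $\frac12$. Let $\chi\colon\R\to[0,1]$ be $1$-Lipschitz with $\chi(t)=1$ for $t\le t_0$ and $\chi(t)=0$ for $t\ge t_0+1$, and put
\[
g_\beta(x):=p_x(\beta)\,\chi\bigl(d(F(x),z_\beta)\bigr).
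\]
Then $\sum_\beta g_\beta\ge\frac12$, and~(iii) holds. Finally, $\Lip(g_\beta|_{B(x,1)})\le c\,p_x(\beta)$ by~\eqref{eq:weights}. This gives~(ii) and also shows that the bounded function $g_\beta$ is Lipschitz.
\end{proof}

\subsection{Deformation of currents}\label{sec:deform}

Let $X$ be any Hadamard space. We recall two constructions for a compactly supported current $Q\in\I_j(X)$.

The first is the geodesic homotopy, see~\cite[Section~2.3]{W05} and~\cite[Section~3.3]{BWY}. If $j\ge1$, $\bdry Q=0$, and $F\colon X\to X$ is a $\Lambda$-Lipschitz map, $\Lambda\ge1$, with $d(x,F(x))\le D$ on $\spt Q$, then
\begin{equation}\label{eq:homotopy}
\Fill(Q-F_\#Q)\le(j+1)D\Lambda^j\,\mass(Q).
\end{equation}
For arbitrary $Q$, the homotopy to a point $z$ gives the cone $z*Q\in\I_{j+1}(X)$. It is additive in $Q$, its support is compact and lies in every convex set containing $z$ and $\spt Q$, and $\mass(z*Q)\le(j+1)D\,\mass(Q)$ if $\spt Q\subset B(z,D)$. Its boundary is $Q-z*\bdry Q$ if $j\ge1$, and $Q-Q(1)[z]$ if $j=0$, where $[z]$ is the unit point mass. We call $Q\in\I_0(X)$ a cycle if $Q(1)=0$, so that $\bdry(z*Q)=Q$ for all cycles.

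The second is slicing, see~\cite[Theorems~5.6 and~5.7]{AK} and~\cite[Section~2]{LW}. If $j\ge1$ and $g\colon X\to\R$ is Lipschitz, then $Q\rstr\{g\le t\}$ is integral for almost every $t$, and the slices
\[
\langle Q,g,t\rangle=\bdry(Q\rstr\{g\le t\})-(\bdry Q)\rstr\{g\le t\}
\]
satisfy $\int\mass(\langle Q,g,t\rangle)\,dt=\mass(Q\rstr dg)$. On Borel subsets of an open set $V$ one has $\|Q\rstr dg\|\le\Lip(g|_V)\,\|Q\|$.

In the rest of this subsection, $F\colon X\to X$ is a $\Lambda$-Lipschitz map, and $g_\beta$, $z_\beta$ and $R$ satisfy (ii) and~(iii) of Theorem~\ref{thm:approx} with $Z=X$. All currents have compact support.

\begin{lem}\label{lem:partition}
Let two finite families of integral currents of positive dimension be given. Then there is a finite Borel partition $\mathcal U$ of $X$, each member of which lies in some $\{g_\beta>0\}$, such that for each of the two families $\mathcal Q$, all $Q\rstr U$ with $Q\in\mathcal Q$ and $U\in\mathcal U$ are integral and
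\[
\sum_{Q\in\mathcal Q}\sum_{U\in\mathcal U}\mass(\bdry(Q\rstr U))\le\sum_{Q\in\mathcal Q}\Bigl(\mass(\bdry Q)+\frac{12\Lambda}R\,\mass(Q)\Bigr).
\]
\end{lem}

\begin{proof}
Let $n$ be the number of indices $\beta$. Choose indices $\beta_1,\beta_2,\dots$ and numbers $t_1,t_2,\ldots\in(0,1)$ independently and uniformly at random. Put $V_i:=\{g_{\beta_i}>t_i\}$ and $U_i:=V_i\setminus(V_1\cup\dots\cup V_{i-1})$. The sets $\{g_\beta>1/(4n)\}$ cover $X$, so almost surely finitely many $U_i$ form a partition of $X$.

For one of the given currents $Q$, put $Q_0:=Q$, $Q_i:=Q_{i-1}\rstr(X\setminus V_i)$ and $\sigma_i:=\langle Q_{i-1},g_{\beta_i},t_i\rangle$. Almost surely all these currents are integral, and
\[
\bdry Q_i=(\bdry Q_{i-1})\rstr(X\setminus V_i)+\sigma_i,\qquad\bdry(Q\rstr U_i)=(\bdry Q_{i-1})\rstr V_i-\sigma_i.
\]
Taking masses and summing over $i$, we get
\[
\sum_i\mass(\bdry(Q\rstr U_i))\le\mass(\bdry Q)+2\sum_i\mass(\sigma_i).
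\]
Dividing $\spt Q$ into Borel sets contained in open balls of radius $R$, we see from~(ii) that $\sum_\beta\mass(Q_{i-1}\rstr dg_\beta)\le\Lambda\mass(Q_{i-1})/R$. Hence, given the first $i-1$ choices, the expectation of $\mass(\sigma_i)$ is at most $\Lambda\mass(Q_{i-1})/(nR)$, whereas that of $\mass(Q\rstr U_i)$ is
\[
\frac1n\int_X\sum_\beta g_\beta\,d\|Q_{i-1}\|\ge\frac{\mass(Q_{i-1})}{2n}.
\]
As $\sum_i\mass(Q\rstr U_i)=\mass(Q)$, it follows that $\E\sum_i\mass(\sigma_i)\le2\Lambda\mass(Q)/R$. Sum this over $Q\in\mathcal Q$. For each of the two families, the total mass of the slices exceeds three times the resulting bound with probability at most $\frac13$. So some partition works for both.
\end{proof}

\begin{prop}\label{prop:deform}
For $k\ge1$ there is a constant $c=c(k,\Lambda)$ such that every compactly supported $S\in\I_{k+1}(X)$ with boundary $T$ satisfies
\[
\Fill(F_\#T)\le cR\,\mass(T)+c\,\frac{\FV_{k+1}(cR^k)}{R^{k+1}}\bigl(\mass(S)+R\,\mass(T)\bigr).
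\]
\end{prop}

\begin{proof}
We define indexed families $\mathcal S_j$, $\mathcal T_j$ of integral $j$-currents and partitions $\mathcal U_j$ by downward induction. Let $\mathcal S_{k+1}$ consist of $S$, let $\mathcal T_{k+1}$ be empty, and let $\mathcal T_k$ consist of $T$. For $1\le j\le k+1$, let $\mathcal U_j$ be given by Lemma~\ref{lem:partition} for $\mathcal S_j$ and $\mathcal T_j$, and let $\mathcal S_{j-1}$ be the family of all $\bdry(Q\rstr U)$ with $Q\in\mathcal S_j$ and $U\in\mathcal U_j$. If $j\le k$, form $\mathcal T_{j-1}$ from $\mathcal T_j$ in the same way. All members of dimension at most $k$ are cycles. Writing $\mass(\mathcal Q)$ for the sum of the masses in a family, we thus have
\begin{equation}\label{eq:families}
\mass(\mathcal S_0)\le c\,\frac{\mass(S)+R\,\mass(T)}{R^{k+1}},\qquad\mass(\mathcal T_j)\le cR^{j-k}\,\mass(T).
\end{equation}
For each $U\in\mathcal U_j$ choose a point $z_U$ with $F(U)\subset B(z_U,\Lambda R)$.

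Put $\mathcal G_0:=\I_0(X)$, and let $\mathcal G_j$ be the group of all compactly supported $Q\in\I_j(X)$ such that $Q_U:=Q\rstr U$ is integral and $\bdry Q_U\in\mathcal G_{j-1}$ for all $U\in\mathcal U_j$. If $Q\in\mathcal G_j$, then $Q_U\in\mathcal G_j$ and $\bdry Q\in\mathcal G_{j-1}$. The members of $\mathcal S_j$ and $\mathcal T_j$ belong to $\mathcal G_j$. Define homomorphisms $P_j\colon\mathcal G_j\to\I_j(X)$ and $H_j\colon\mathcal G_j\to\I_{j+1}(X)$ by $P_0:=F_\#$, $H_0:=0$, and
\begin{align*}
P_jQ&:=\sum_{U\in\mathcal U_j}z_U*P_{j-1}\bdry Q_U,\\
H_jQ&:=\sum_{U\in\mathcal U_j}z_U*\bigl(F_\#Q_U-P_jQ_U-H_{j-1}\bdry Q_U\bigr).
\end{align*}
By induction on $j$, all currents over which cones are taken here are cycles, and
\[
\bdry P_j=P_{j-1}\bdry,\qquad\bdry H_j+H_{j-1}\bdry=F_\#-P_j.
\]
In particular,
\begin{equation}\label{eq:decomp}
F_\#T=\bdry H_kT+\bdry P_{k+1}S.
\end{equation}

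Only sets $U$ that meet $\spt Q$ contribute to the above sums. As balls are convex, it follows by induction that $P_jQ$ and $H_jQ$ are supported in $B(z,s+\Lambda R)$ whenever $F(\spt Q)\subset B(z,s)$. Therefore the base of each cone with apex $z_U$ is supported in $B(z_U,2\Lambda R)$, and taking the cone multiplies the mass by at most $cR$. From~\eqref{eq:families} we now obtain, successively for $j=1,\dots,k$,
\[
\sum_{Q\in\mathcal T_j}\sum_{U\in\mathcal U_j}\mass(P_jQ_U)\le cR^{j-k}\,\mass(T),\qquad\sum_{Q\in\mathcal T_j}\mass(H_jQ)\le cR^{j-k+1}\,\mass(T).
\]
Thus $\mass(H_kT)\le cR\,\mass(T)$.

By the additivity of cones, $P_{k+1}S$ is a sum of at most $\mass(\mathcal S_0)$ geodesic simplices
\[
\pm\,z_{U_{k+1}}*(\cdots*(z_{U_1}*[F(x)])\cdots),
\]
where $U_j\in\mathcal U_j$ and $x$ lies in the closure of every $U_j$. The vertices of such a simplex belong to $B(F(x),\Lambda R)$. Its boundary is a signed sum of $k+2$ geodesic $k$-simplices with vertices in this ball, and so has mass at most $cR^k$. Hence
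\[
\Fill(\bdry P_{k+1}S)\le\mass(\mathcal S_0)\,\FV_{k+1}(cR^k).
\]
In view of~\eqref{eq:families} and~\eqref{eq:decomp}, this completes the proof.
\end{proof}

\subsection{The isoperimetric inequality}\label{sec:isop}

Besides~\eqref{eq:subeucl}, we use the following results of Wenger, valid in every Hadamard space for $j\ge1$. There is a constant $D_j$ such that
\begin{equation}\label{eq:eucl}
\Fill(T)\le D_j\,\mass(T)^{(j+1)/j}
\end{equation}
for all cycles $T\in\I_j(X)$, and a compactly supported cycle $T$ has a compactly supported filling $S$ with $\mass(S)=\Fill(T)$ \cite[Corollary~1.4 and Theorem~1.6]{W05}. If $x\in\spt S$ and $d(x,\spt T)>1$, then $\|S\|(B(x,1))$ is bounded below by a positive constant depending only on $j$ \cite[Corollary~4.4]{W06}.

The next lemma is a variant of a standard argument, compare~\cite[Theorem~10.6]{AK} and~\cite[Lemma~3.4]{W05}.

\begin{lem}\label{lem:regular}
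For $k\ge1$ there is a constant $a>0$ such that for every cycle $T\in\I_k(X)$ there exists $W\in\I_{k+1}(X)$ for which $T':=T-\bdry W$ satisfies $\mass(T')+\mass(W)\le\mass(T)$ and
\[
\|T'\|(B(x,r))\ge\min\{a,(ar/k)^k\}\qquad\text{for all }x\in\spt T',\ r>0.
\]
In particular, $\spt T'$ is compact.
\end{lem}

\begin{proof}
The group $\I_{k+1}(X)$ is complete for the norm $\mass(U)+\frac12\mass(\bdry U)$. Ekeland's variational principle, applied to $W\mapsto\mass(T-\bdry W)$ with initial point $0$, gives $W$ such that $\mass(T')+\mass(W)\le\mass(T)$ and
\begin{equation}\label{eq:ekeland}
\mass(T')\le\mass(T'-\bdry U)+\mass(U)+\tfrac12\mass(\bdry U)\qquad\text{for all }U\in\I_{k+1}(X).
\end{equation}
Let $x\in\spt T'$, $T'_r:=T'\rstr B(x,r)$ and $\mu(r):=\mass(T'_r)>0$. For almost every $r$, the current $T_r'$ is integral and $\mass(\bdry T'_r)\le\mu'(r)$. Suppose that for such an $r$ we have $\mu(r)\le a$ and $\mu'(r)<a\mu(r)^{(k-1)/k}$. If $a=a(k)\le1$ is small enough, there is $Q\in\I_k(X)$ with $\bdry Q=\bdry T'_r$ and $\mass(Q)\le\mu(r)/10$. For $k\ge2$ this follows from~\eqref{eq:eucl}, and for $k=1$ we have $\bdry T'_r=0$. By~\eqref{eq:eucl} again, $T'_r-Q$ has a filling $U$ with $\mass(U)\le\mu(r)/10$, provided that $a$ is small. Now~\eqref{eq:ekeland} gives
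\[
\mu(r)\le\bigl(\tfrac1{10}+\tfrac1{10}+\tfrac{11}{20}\bigr)\mu(r),
\]
which is impossible. Hence $(\mu^{1/k})'\ge a/k$ almost everywhere on $\{\mu\le a\}$, and the lower bound follows by integration. It implies that the closed set $\spt T'$ is totally bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda$ and $R_0$ be as in Theorem~\ref{thm:approx}, and let $c_1=c_1(k,\Lambda)$ be the constant of Proposition~\ref{prop:deform}. These constants do not depend on $R$. By~\eqref{eq:subeucl} we can therefore fix $R>\max\{R_0,1\}$ such that
\begin{equation}\label{eq:scale}
c_1\FV_{k+1}(c_1R^k)\le\tfrac12R^{k+1}.
\end{equation}
From now on $c$ denotes constants depending only on $k$, $\Lambda$ and $R$.

Let $T\in\I_k(X)$ be a cycle of mass $v$, and let $T'$ be as in Lemma~\ref{lem:regular}. Then $\mass(T')\le v$ and $\Fill(T)\le\Fill(T')+v$. We may assume that $T'\ne0$. Let $S$ be a compactly supported filling of $T'$ with $\mass(S)=\Fill(T')\le D_kv^{(k+1)/k}$, and let $A$ be a maximal subset of $\spt S$ whose points are at mutual distance at least $7$. If a point of $A$ is within distance $2$ of $\spt T'$, then the ball of radius $3$ about it carries a definite amount of $\|T'\|$. Otherwise that ball carries a definite amount of $\|S\|$. These balls are disjoint, so $N:=|A|\le c\,(v+v^{(k+1)/k})$, and
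\[
1+\log N\le c\log(2+v).
\]

Apply Theorem~\ref{thm:approx} with $Z=X$ to the inclusion $f\colon A\to X$. Every point $x\in\spt T'\subset\spt S$ is within distance $7$ of $A$, and hence $d(x,F(x))\le c\log(2+v)$. By~\eqref{eq:homotopy}, Proposition~\ref{prop:deform} and~\eqref{eq:scale},
\[
\mass(S)\le\Fill(T'-F_\#T')+\Fill(F_\#T')\le c\,v\log(2+v)+c\,v+\tfrac12\mass(S).
\]
Thus $\Fill(T')=\mass(S)\le c\,v\log(2+v)$, and the theorem follows.
\end{proof}

\subsection{Optimality}\label{sec:optimal}

We follow Stadler~\cite{Sta}, using hyperbolic $k$-manifolds in place of his products of hyperbolic surfaces with flat tori.

\begin{proof}[Proof of Proposition~\ref{prop:optimal}]
Let $M=\mathbb H^k/\Gamma$ be a closed oriented arithmetic hyperbolic manifold whose group $\Gamma$ is embedded in some $\mathrm{GL}_l(\Z)$. The kernel $\Gamma_q$ of reduction modulo $q\ge2$ is a normal subgroup of index at most $q^{l^2}$. A non-trivial element of $\Gamma_q$ has an entry of absolute value at least $q-1$, so its word length in $\Gamma$ is at least a constant times $\log q$. By normality and the \v{S}varc--Milnor lemma, there is $c_0>0$ such that for all large $q$, the manifold $M_q:=\mathbb H^k/\Gamma_q$ has injectivity radius greater than $\pi L_q$, where $L_q:=c_0\log q$. After rescaling by $1/L_q$ it is CAT(1), and the Euclidean cone over it is CAT(0) \cite[II.4.16, II.3.14]{BH}. Let $X_q$ be the closed ball of radius $L_q$ about the vertex of this cone. For each large $q$, attach the vertex of $X_q$ to the point $(q,0,\dots,0)\in\R^\nu$. The result is a proper Hadamard space $X$.

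If $x\in X_q$ is at distance $t>0$ from the vertex, then $B(x,t/2)$ is bi-Lipschitz equivalent, with a universal constant, to a subset of the product of $\R$ with $\mathbb H^k$ rescaled by the factor $t/L_q\le1$. Consequently, in any asymptotic cone of $X$, every point outside the limit of $\R^\nu$ has a neighborhood that embeds bi-Lipschitzly into the product of $\R$ with an $\R$-tree. Such a product has geometric dimension at most $2\le\nu$. So no asymptotic cone contains a Euclidean $(\nu+1)$-ball, and $X$ has asymptotic rank $\nu$.

Let $S_q\in\I_{k+1}(X_q)$ be the current induced by the oriented cone, and put $T_q:=\bdry S_q$. Then
\[
v_q:=\mass(T_q)=\vol(M_q)\le q^{l^2}\vol(M),\qquad\mass(S_q)=\frac{L_qv_q}{k+1}.
\]
As $X_q$ has Hausdorff dimension $k+1$, we have $\I_{k+2}(X_q)=0$. Every $(k+1)$-cycle in $X_q$ bounds a cone and therefore vanishes, so $k$-cycles in $X_q$ have unique fillings there. Since $X_q$ is a $1$-Lipschitz retract of $X$, it follows that $\Fill(nT_q)=n\,\mass(S_q)$ for all $n\ge1$. Given a large $v$, choose $q$ maximal with $q^{l^2}\vol(M)\le v$, and then $n$ maximal with $nv_q\le v$. We obtain
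\[
\FV_{k+1}(v)\ge\frac{L_q\,nv_q}{k+1}\ge\frac{c_0\,v\log q}{2(k+1)}\ge c\,v\log v.\qedhere
\]
\end{proof}

\subsection{Lipschitz extensions}\label{sec:extension}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
After rescaling $Z$ we may assume that the given map $f\colon A\to X$ is $1$-Lipschitz. Let $\Lambda=\Lambda(n)$ be as in Theorem~\ref{thm:approx}, and fix $a_0\in A$. For a finite set $E\subset Z$ containing $a_0$, choose $R>0$ so small that $\Lambda R(1+\log|E|)$ is less than all distances between distinct points of $E$. Apply Theorem~\ref{thm:approx} to $f|_{A\cap E}$, and define $F_E\colon E\to X$ by $F_E:=f$ on $A\cap E$ and $F_E:=F$ on $E\setminus A$. By~(i), $F_E$ is $(\Lambda+2)$-Lipschitz.

Let $\omega$ be an ultrafilter on the collection of these sets $E$ that contains $\{E:x\in E\}$ for every $x\in Z$. Since $F_E(a_0)=f(a_0)$, the maps $F_E$ induce a $(\Lambda+2)$-Lipschitz map from $Z$ into the ultrapower $X_\omega$ of $X$, and this map extends $f$. The space $X_\omega$ is CAT(0) and contains $X$ as a complete convex subset. Composing with the nearest point projection onto $X$, we obtain the desired extension, with $c_n:=\Lambda+2$.
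\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} L.~Ambrosio, B.~Kirchheim, \emph{Currents in metric spaces}, Acta Math. 185 (2000), 1--80.

\bibitem{BWY} G.~Basso, S.~Wenger, R.~Young, \emph{Undistorted fillings in subsets of metric spaces}, Adv. Math. 423 (2023), 109024.

\bibitem{BHMZ} O.~Bousquet, S.~Hanneke, S.~Moran, N.~Zhivotovskiy, \emph{Proper learning, Helly number, and an optimal SVM bound}, arXiv:2005.11818.

\bibitem{BF} E.~Breuillard, K.~Fujiwara, \emph{On the joint spectral radius for isometries of non-positively curved spaces and uniform growth}, arXiv:1804.00748.

\bibitem{BH} M.~R.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CL} P.-E.~Caprace, A.~Lytchak, \emph{At infinity of finite-dimensional CAT(0) spaces}, Math. Ann. 346 (2010), 1--21.

\bibitem{CS} K.~L.~Clarkson, P.~W.~Shor, \emph{Applications of random sampling in computational geometry, II}, Discrete Comput. Geom. 4 (1989), 387--421.

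\bibitem{DLPS} C.~Dru\c{t}u, U.~Lang, P.~Papasoglu, S.~Stadler, \emph{Minimal tetrahedra and an isoperimetric gap theorem in non-positive curvature}, arXiv:2502.03389.

\bibitem{GL} T.~Goldhirsch, U.~Lang, \emph{Characterizations of higher rank hyperbolicity}, arXiv:2112.15565.

\bibitem{Gro} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{JL} M.~J{\o}rgensen, U.~Lang, \emph{Geodesic spaces of low Nagata dimension}, Ann. Fenn. Math. 47 (2022), 83--88.

\bibitem{KT} J.~Kleinberg, \'E.~Tardos, \emph{Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields}, J. ACM 49 (2002), 616--639.

\bibitem{Kle} B.~Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999), 409--456.

\bibitem{LPS} U.~Lang, B.~Pavlovi\'c, V.~Schroeder, \emph{Extensions of Lipschitz maps into Hadamard spaces}, Geom. Funct. Anal. 10 (2000), 1527--1553.

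\bibitem{LS} U.~Lang, T.~Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. 2005, no.~58, 3625--3655.

\bibitem{LSU} U.~Lang, S.~Stadler, D.~Urech, \emph{Isoperimetric inequalities in Hadamard spaces of asymptotic rank two}, arXiv:2506.04882.

\bibitem{LW} U.~Lang, S.~Wenger, \emph{The pointed flat compactness theorem for locally integral currents}, Comm. Anal. Geom. 19 (2011), 159--189.

\bibitem{Lyt} A.~Lytchak, \emph{Rigidity of spherical buildings and joins}, Geom. Funct. Anal. 15 (2005), 720--752.

\bibitem{MT} F.~McSherry, K.~Talwar, \emph{Mechanism design via differential privacy}, Proc. 48th IEEE Symposium on Foundations of Computer Science (2007), 94--103.

\bibitem{PS} P.~Papasoglu, E.~Swenson, \emph{Asymptotic dimension of 3-dimensional CAT(0) manifolds}, arXiv:2609.01819.

\bibitem{Pet} J.~W.~Peteranderl, \emph{Linear isoperimetric filling inequalities in Hadamard spaces at and above the asymptotic rank}, arXiv:2608.26059.

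\bibitem{Sta} S.~Stadler, \emph{CAT(0) spaces without linear filling at the asymptotic rank}, arXiv:2609.33633.

\bibitem{Stu} K.-T.~Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003), 357--390.

\bibitem{W05} S.~Wenger, \emph{Isoperimetric inequalities of Euclidean type in metric spaces}, Geom. Funct. Anal. 15 (2005), 534--554.

\bibitem{W06} S.~Wenger, \emph{Filling invariants at infinity and the Euclidean rank of Hadamard spaces}, Int. Math. Res. Not. 2006, Art. ID 83090.

\bibitem{W11} S.~Wenger, \emph{The asymptotic rank of metric spaces}, Comment. Math. Helv. 86 (2011), 247--275.

\bibitem{Wcpt} S.~Wenger, \emph{Compactness for manifolds and integral currents with bounded diameter and volume}, Calc. Var. Partial Differential Equations 40 (2011), 423--448.

\end{thebibliography}

\end{document}
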